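\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\simp}{\bigtriangleup}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\CBall}{\overline{\mathbb{B}}}
\newcommand{\HM}{\mathcal{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Hq}{\tilde H_{q-1}}
\newcommand{\eps}{\varepsilon}

\title[Menger-like curvature at the critical exponent]
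{Geometric Sobolev-like embedding for Menger-like curvature at the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Kolasi\'nski proved that an $m$-fine set with finite Menger-like energy
  $\E_p^l$, where $p>ml$, is a $C^{1,1-ml/p}$ manifold. We treat the scale
  invariant exponent $p=ml$, and we replace the metric hypotheses on the set by
  a linking condition which every closed topological manifold satisfies. For
  $ml>1$, a compact set satisfies this condition and has finite
  $\E_{ml}^l$-energy if and only if it is a closed manifold with bilipschitz
  charts of class $W^{1+1/l,ml}$. The charts are controlled by the local energy
  alone. This answers a question of David and Vellis. The main tool is a
  bilipschitz Reifenberg theorem which does not need square summable flatness.
  It also shows that graphs of real valued $W^{2,m}$ functions on $\R^m$ have
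  local bilipschitz parameterizations, as Toro proved for $m=2$.
\end{abstract}

\maketitle

\section*{Introduction}

The Menger curvature of three points is the reciprocal of their circumradius. In
higher dimensions we use the variant of a curvature of Lerman and
Whitehouse~\cite{LW} studied by Kolasi\'nski~\cite{Kol}. Let $1\le m<n$ and
$q=n-m$. Writing $\simp$ for the convex hull, put
\[
  \K(x_0,\ldots,x_{m+1})
  =\frac{\HM^{m+1}(\simp(x_0,\ldots,x_{m+1}))}{\diam(x_0,\ldots,x_{m+1})^{m+2}}\,,
\]
with $\K=0$ if all the points coincide. For a compact set $\Sigma\subseteq\R^n$,
$l\in\{1,\ldots,m+2\}$ and $p>0$ let
\begin{gather*}
  \K_l(x_0,\ldots,x_{l-1})=\sup_{x_l,\ldots,x_{m+1}\in\Sigma}\K(x_0,\ldots,x_{m+1})\,,\\
  \mu(A)=\int_{\Sigma\cap A}\int_\Sigma\cdots\int_\Sigma
  \K_l^p\ d\HM^m_{x_{l-1}}\cdots d\HM^m_{x_0}\,,
  \qquad \E_p^l(\Sigma)=\mu(\R^n)\,.
\end{gather*}
We call $\mu$ the \emph{energy measure}.\footnote{One may also integrate over
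  $\Sigma^l$ with respect to $\HM^{ml}$, and discard any atoms of $\mu$. The two
  conventions agree on Lipschitz manifolds. Before $\Sigma$ is known to be one,
  the form of $\mu$ enters only in Lemma~\ref{lem:flat}, where the inequality
  $\HM^{ml}(\prod A_i)\ge c\prod\HM^m(A_i)$ of \cite[Proposition~7.1]{Fal}
  suffices.} The energy is scale invariant exactly when $p=ml$.

For $x\in\Sigma$, with $P$ ranging over affine $m$-planes through $x$, define
\begin{align*}
  \beta(x,r)&=\frac1r\inf_P\sup_{y\in\Sigma\cap\Ball(x,r)}\dist(y,P)\,,\\
  \theta(x,r)&=\frac1r\inf_P\max\Big\{\sup_{y\in\Sigma\cap\Ball(x,r)}\dist(y,P),
  \sup_{y\in P\cap\Ball(x,r)}\dist(y,\Sigma)\Big\}\,.
\end{align*}
We call $\Sigma$ \emph{$m$-fine} if there are $A,M,r_0>0$ such that
\begin{equation}\label{eq:fine}
  \HM^m(\Sigma\cap\Ball(x,r))\ge Ar^m
  \quad\text{and}\quad \theta(x,r)\le M\beta(x,2r)
  \qquad\text{for }x\in\Sigma,\ r\le r_0\,.
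\end{equation}
This includes the $m$-fine sets of~\cite{Kol}. The main result of that paper,
\cite[Theorem~3]{Kol}, extends work of Strzelecki and von der Mosel on
surfaces~\cite{SvdM1}. It says that an $m$-fine set with $\E_p^l(\Sigma)\le E$ for
some $p>ml$ is a closed $C^{1,1-ml/p}$ manifold, and that the size and the
H\"older norm of its graph patches are controlled by $E$, $m$, $l$ and $p$. The
manifolds in question were later characterized by Sobolev regularity of their
graph functions~\cite{BK,KSvdM1}, and compactness was proved in~\cite{KSvdM2}.

Recently David and Vellis~\cite{DV} obtained $C^{1,\alpha}$ regularity for $p>ml$
when $\Sigma$ is a linearly locally contractible (LLC) topological manifold. For
$m\ge3$ they also constructed LLC spheres with finite $\E_p^{m+2}$-energy for all
$p<m(m+2)$ which are not quasisymmetric to the round sphere. They asked whether a
compact LLC manifold with finite energy at $p=m(m+2)$ has local quasisymmetric,
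or even bilipschitz, parameterizations. Earlier results on scale invariant
energies include the topological self-avoidance of curves with finite integral
Menger curvature for $p=3$~\cite{SSvdM}, and the theorem of K\"afer and von der
Mosel~\cite{KvdM} on M\"obius invariant energies of sets satisfying a priori
projection and density conditions.

We settle the case $p=ml$ for all $m$, $n$ and $l$, and we remove the metric
hypotheses for all $p\ge ml$. Since the energy decreases on passing to subsets,
holes must be excluded somehow. Let $\Hq$ denote reduced singular homology with
coefficients in $\Z_2$. Our condition is
\begin{equation}\label{Lk}\tag{\texttt{Lk}}
  \exists R\in(0,\infty]\ \ \forall x\in\Sigma\ \ \forall r<R\quad
  \Hq(\Ball(x,r)\setminus\Sigma)\to\Hq(\Ball(x,R)\setminus\Sigma)
  \ \text{ is not zero.}
\end{equation}
In words, arbitrarily small cycles near each point are linked with $\Sigma$. No
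bound on the measure or the dimension of $\Sigma$ is assumed. The condition holds
for every closed topological $m$-manifold in $\R^n$, however wild, and for the
admissible sets of~\cite{Kol,SvdM2}; see Section~\ref{sec:lk}.

For a map $f$ on an open subset $\Omega$ of an $m$-plane we use the scale
invariant seminorms
\[
  [f]_1=\|D^2f\|_{L^m(\Omega)}\,,\qquad
  [f]_l=\Big(\int_\Omega\int_\Omega
  \frac{\|Df(x)-Df(y)\|^{ml}}{|x-y|^{2m}}\,dx\,dy\Big)^{1/(ml)}\quad(l\ge2)
\]
of the spaces $W^{1+1/l,ml}$. A compact set is a \emph{closed Lipschitz
$W^{1+1/l,ml}$-manifold} if it is covered by relatively open sets $f(\Omega)$
with $f$ bilipschitz and $[f]_l<\infty$.

\begin{introthm}\label{thm:main}
  Let $\Sigma\subseteq\R^n$ be a compact set which satisfies \eqref{Lk} or is
  $m$-fine. Assume that $\E_p^l(\Sigma)<\infty$ for some $p\ge ml$.
  \begin{enumerate}[label=\textup{(\alph*)}]
  \item If $p=ml$, then $\Sigma$ is a closed Lipschitz $W^{1+1/l,ml}$-manifold.
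  \item If $p>ml$, then $\Sigma$ is a closed $C^{1,1-ml/p}$ manifold and the
    uniform estimates of \cite[Theorem~3]{Kol} hold.
  \end{enumerate}
  Conversely, if $ml>1$, every closed Lipschitz $W^{1+1/l,ml}$-manifold
  satisfies \eqref{Lk} and has finite $\E_{ml}^l$-energy.
\end{introthm}

Part (a) with $l=m+2$ answers the question of David and Vellis in its bilipschitz
form, without the LLC assumption. For $p<ml$ the set need not be a manifold, and
for $p=ml>1$ it need not be a Lipschitz graph (Section~\ref{sec:examples}). At the
critical exponent the total energy cannot determine the size of a chart. The
uniform estimate takes the following form instead.

\begin{introthm}\label{thm:uniform}
  There are $e_0,c,C>0$, depending only on $m$, $n$ and $l$, with the following
  property. Let $\Sigma$ be as in Theorem~\ref{thm:main} with $p=ml$. Let
  $a\in\Sigma$, $r>0$ and $\mu(\Ball(a,r))\le e$, where $0<e\le e_0$. Then there
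  are an $m$-plane $P\ni a$ and a $(1+Ce^{1/p})$-bilipschitz map
  $f:P\cap\Ball(a,2cr)\to\Sigma$ whose image contains $\Sigma\cap\Ball(a,cr)$
  and which satisfies $[f]_l\le Ce^{1/p}$.
\end{introthm}

With no hypothesis besides finite energy, the topologically essential part of the
set is still a manifold.

\begin{introcor}\label{cor:any}
  Let $\Sigma\subseteq\R^n$ be any compact set with $\E_p^l(\Sigma)<\infty$ for
  some $p\ge ml$. Then $\Sigma$ contains a closed manifold $\Sigma_0$, possibly
  empty, with the regularity stated in Theorem~\ref{thm:main}, such that
  $\Hq(\R^n\setminus\Sigma)\to\Hq(\R^n\setminus\Sigma_0)$ is an isomorphism.
\end{introcor}

The bilipschitz versions of Reifenberg's theorem~\cite{Rei} due to
Toro~\cite{Toro2} and to David and Toro~\cite{DT} require a bound on
$\sum_k\beta(x,2^{-k})^2$ or a similar square sum. The critical energy gives no
such bound when $ml>2$. What it gives is a bound for the flatness by a power of a
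finite measure, and we show that any power is enough.

\begin{introthm}\label{thm:param}
  For $\gamma\in(0,1]$ there are $\eps_0,C>0$, depending only on $n$ and
  $\gamma$, with the following property. Let $\Sigma\subseteq\R^n$ be closed,
  $0\in\Sigma$ and $0<\eps\le\eps_0$. Let $\nu$ be a Borel measure with
  $\nu(\R^n)\le1$ such that
  \begin{equation}\label{eq:hyp}
    \theta(z,r)\le\eps\sup_{s\ge r}\Big(\frac rs\,\nu(\Ball(z,s))\Big)^\gamma
    \qquad\text{for }z\in\Sigma\cap\CBall(0,3),\ 0<r\le1000\,.
  \end{equation}
  Then there are an $m$-plane $P\ni0$ and a $(1+C\eps)$-bilipschitz map
  $f:P\cap\Ball(0,2)\to\Sigma$ with $|f(x)-x|\le C\eps$, whose image contains
  $\Sigma\cap\Ball(0,1)$.
\end{introthm}

\begin{introcor}\label{cor:toro}
  Let $m\ge2$ and let $u\in W^{2,m}_{\mathrm{loc}}(\R^m)$ be real valued. For
  every $L>1$, each point of the graph of $u$ has a neighborhood in the graph
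  which is $L$-bilipschitz to an $m$-dimensional ball.
\end{introcor}

For $m=2$ bilipschitz parameterizations of such graphs are due to
Toro~\cite{Toro1}; see also M\"uller and \v{S}ver\'ak~\cite{MS}. We have not found
the case $m\ge3$ in the literature. Theorem~\ref{thm:param} is close in spirit to
the two-dimensional results of Bonk and Lang~\cite{BL} and of Bonk, Heinonen and
Saksman~\cite{BHS}.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects elementary facts and shows that small energy
makes $\Sigma$ flat outside a set of small measure. In Section~\ref{sec:link} we
use \eqref{Lk} to turn this into lower Ahlfors regularity and a bound on
$\theta$. Section~\ref{sec:param}, which does not involve the energy, contains the
proofs of Theorem~\ref{thm:param} and Corollary~\ref{cor:toro}. The remaining
results and the examples are in Section~\ref{sec:optimal}.

\section{Preliminaries}\label{sec:prelim}

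\subsection{Notation}
Balls $\Ball(x,r)$ are open, $\Ball(x,\infty)=\R^n$, and $r_k=2^{-k}$ for
$k\in\Z$. The Lebesgue measure of $A\subseteq\R^n$ is $|A|$, and
$\omega_n=|\Ball(0,1)|$. A \emph{plane} is an affine $m$-plane. We write $\Pi_P$
for the orthogonal projection onto a plane $P$, $\pi_P$ for its linear part, and
$\pi_P^\perp=I-\pi_P$. Unless we say otherwise, constants $c,C$ depend only on
$m$, $n$ and, where these occur, on $l$, $p$ and $\gamma$.

The function $\K_l$ is lower semicontinuous, and by Fatou's lemma so are its
partial integrals. Thus $\mu$ is well defined even if $\HM^m$ is not
$\sigma$-finite on $\Sigma$. If the energy is finite, then $\mu$ is a finite
measure without atoms, so
\begin{equation}\label{eq:noatoms}
  \lim_{r\to0}\ \sup_x\mu(\Ball(x,r))=0\,.
\end{equation}

\subsection{Approximating planes}
We have $\beta\le\theta\le1$. A plane attaining the infimum in $\theta(z,r)$
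exists; we call it \emph{optimal for $(z,r)$}. A \emph{$c$-frame in $\Ball(z,r)$}
is a tuple $x_0,\ldots,x_m$ of points of this ball with
$\HM^m(\simp(x_0,\ldots,x_m))\ge cr^m$.

\begin{lem}\label{lem:planes}
  Let $\Sigma$ be closed and $z\in\Sigma$.
  \begin{enumerate}[label=\textup{(\roman*)}]
  \item If a $c$-frame in $\Ball(z,r)$ lies within $tr$ of each of the planes
    $P$ and $Q$, then, with $C=C(n,c)$,
    \begin{equation}\label{eq:planes}
      \|\pi_P-\pi_Q\|\le Ct\,,\qquad
      |\Pi_P(y)-\Pi_Q(y)|\le Ct(r+|y-z|)\quad\text{for }y\in\R^n\,.
    \end{equation}
  \item There are $\theta_*,c_*>0$ such that if $\theta(z,r)\le\theta_*$, then
    one can find $w_0=z$ and $w_1,\ldots,w_m\in\Sigma$ for which any points
    $x_i\in\Ball(w_i,c_*r)$ form a $c_*$-frame in $\Ball(z,r)$ with
    $|x_0-x_1|\ge r/8$.
  \item Let $w\in\Sigma$, $\Ball(w,2s)\subseteq\Ball(z,r)$ and $s\ge r/10$. Then
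    $\theta(w,s)\le C\theta(z,r)$, and optimal planes $P$ for $(w,s)$ and $Q$ for
    $(z,r)$ satisfy \eqref{eq:planes} with $t=\theta(z,r)$.
  \end{enumerate}
\end{lem}

\begin{proof}
  (i) Let $P'=\aff\{x_0,\ldots,x_m\}$. Unit vectors parallel to $P'$ are
  combinations of the vectors $(x_i-x_0)/r$ with bounded coefficients. Hence
  $\|\pi_P-\pi_{P'}\|=\|\pi_P^\perp\pi_{P'}\|\le Ct$, and the same holds for $Q$.
  Moreover $|\Pi_P(x_0)-\Pi_Q(x_0)|\le2tr$.

  (ii) Take orthonormal vectors $e_1,\ldots,e_m$ parallel to an optimal plane,
  and let $w_i$ be a point of $\Sigma$ nearest to $z+re_i/4$.

  (iii) The claims are trivial unless $t$ is small. Translating $Q$ by at most
  $tr$, so that it passes through $w$, gives the first one. For the second, apply
  (i) to the points $w_i$ given by (ii) for $\Ball(w,s)$.
\end{proof}

\subsection{Voluminous simplices}
A simplex near a plane has small volume. More precisely (see \cite[\S1.4]{Kol}),
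if $T=(x_0,\ldots,x_{m+1})\in\Sigma^{m+2}$ and $\diam T<r\le2\diam T$, then
\begin{equation}\label{eq:Kbeta}
  \K(T)\le C\beta(x_0,r)/r\,.
\end{equation}
In the opposite direction we adapt the argument of \cite[\S2.1]{Kol}. Without
Ahlfors regularity it gives flatness only up to an exceptional set.

\begin{defin}
  Let $x\in\R^n$. We say that $\Sigma$ is \emph{$\delta$-flat in measure} in
  $\Ball(x,r)$ if there is a plane $P$ such that
  $Z=\{y\in\Sigma\cap\Ball(x,r):\dist(y,P)>\delta r\}$ satisfies
  $\HM^m(Z)\le\delta r^m$.
\end{defin}

\begin{lem}\label{lem:flat}
  There is $\gamma_0=\gamma_0(m,n,l,p)\in(0,1)$ such that every compact set
  $\Sigma$ is $\delta$-flat in measure in $\Ball(x,r)$ whenever
  $\delta>C\big(r^{p-ml}\mu(\Ball(x,r))\big)^{\gamma_0}$.
\end{lem}

\begin{proof}
  By scaling let $r=1$. Suppose that $\Sigma$ is not $\delta$-flat in measure in
  $\Ball(x,1)$; then $\delta<1$. Put $\eta=c\delta^{m+1}$ with $c$ small, and
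  split $\Sigma\cap\Ball(x,1)$ into at most $C\eta^{-n}$ Borel pieces of diameter
  at most $\eta$. Discard the pieces of measure less than $c\delta\eta^n$. Their
  total measure is at most $\delta$. Pick a point in each remaining piece. The
  chosen points do not lie within $\delta/2$ of any plane, so among them we can
  successively find $x_0,\ldots,x_{m+1}$ with
  $\dist(x_i,\aff\{x_0,\ldots,x_{i-1}\})>\delta/2$. They span a simplex of volume
  at least $(\delta/2)^{m+1}/(m+1)!$. The volume is a Lipschitz function of the
  vertices, so $\K\ge c\delta^{m+1}$ on the product of the corresponding pieces.
  Therefore $\mu(\Ball(x,1))\ge(c\delta\eta^n)^l(c\delta^{m+1})^p$, which is a
  constant times a power of $\delta$.
\end{proof}

\subsection{Sets satisfying the linking condition}\label{sec:lk}
Let $\Sigma$ be a closed topological $m$-manifold and let $U$ be a ball or
$\R^n$. Alexander and Poincar\'e duality with $\Z_2$ coefficients give
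\[
  \Hq(U\setminus\Sigma)\cong H_q(U,U\setminus\Sigma)
  \cong H^m_c(\Sigma\cap U)\cong H_0(\Sigma\cap U)\,,
\]
naturally with respect to inclusions. Hence \eqref{Lk} holds with $R=\infty$. The
same is true for the admissible sets of \cite[\S3.1]{Kol}. There, each point of a
dense subset is the center of a sphere with linking number one, and the cone
condition lets this sphere shrink to its center without meeting~$\Sigma$.

\section{Linking and uniform Ahlfors regularity}\label{sec:link}

The goal of this section is the following statement.

\begin{prop}\label{prop:link}
  There is $\delta_0=\delta_0(n)>0$ with the following property. Let $\Sigma$ be
  compact and satisfy \eqref{Lk}. Let $a\in\Sigma$, $25r<R$ and
  $0<\delta\le\delta_0$. If $\Sigma$ is $\delta$-flat in measure in every ball
  contained in $\Ball(a,25r)$, then
  \[
    \HM^m(\Sigma\cap\Ball(a,r))\ge cr^m
    \qquad\text{and}\qquad\theta(a,r)\le C\delta^{1/m}\,.
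  \]
\end{prop}

The idea of obtaining large projections by carrying linked spheres from small
scales to large ones comes from \cite{SvdM1,SvdM2} and \cite[\S3]{Kol}. We have no
tangent cone to start from, and no cones disjoint from $\Sigma$ to move in. We
start instead from a random triangulation, much as in the Federer--Fleming
deformation theorem, and we avoid the exceptional sets by translations.

Put $U=\Ball(a,R)$. A \emph{cell} is a compact convex set $D$ of dimension $q$.
Its relative boundary $\partial D$ is \emph{free} if it lies in
$U\setminus\Sigma$ and its fundamental class vanishes in
$\Hq(U\setminus\Sigma)$. This is so whenever $D\subseteq U\setminus\Sigma$. We say
that a pair $(x,s)$ is \emph{linked} if there is a cell $D\subseteq\CBall(0,s)$
such that
\[
  |\{y\in\Ball(x,s):y+\partial D\text{ is not free}\}|\ge c_0s^n\,.
\]
The constant $c_0=c_0(n)\le4^{-n}\omega_n/2$ is fixed in the next proof.

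\subsection{Linking at a small scale}

\begin{lem}\label{lem:seed}
  For every sufficiently small $s>0$ there is $x\in\Ball(a,r)$ such that $(x,s)$
  is linked.
\end{lem}

\begin{proof}
  By \eqref{Lk} there is a reduced $(q-1)$-cycle $\zeta$ in
  $\Ball(a,r)\setminus\Sigma$ which does not bound in $U\setminus\Sigma$. It
  bounds a chain in $\Ball(a,r)$. Put $h=s/(\sqrt n+2)$ and take the standard
  triangulation of $\R^n$ with vertex set $h\Z^n$. Let $K_0\subseteq K_1$ be the
  unions of the closed simplices meeting $\zeta$ and the chain, respectively. For
  small $s$ their $h$-neighborhoods lie in $\Ball(a,r)\setminus\Sigma$ and
  $\Ball(a,r)$, respectively. In $K_0$ the cycle $\zeta$ is homologous to a
  simplicial cycle $\partial(F_1+\cdots+F_N)$, where the $F_i$ are $q$-simplices
  of $K_1$.

  Move each vertex $v$ of $K_1$ to $v+\xi_v$, where the $\xi_v$ are independent
  and uniform in $\Ball(0,h)$. Almost surely each $F_i$ becomes a cell $F_i'$, and
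  $\sum\partial F_i'$ is homologous to $\zeta$ in $U\setminus\Sigma$. Hence almost
  surely at least one of the events ``$\partial F_i'$ is not free'' occurs. Each
  event is independent of the family of those whose simplices have no vertex in
  common with $F_i$, and this family omits at most $d=d(n)$ other events. The
  Lov\'asz local lemma \cite[Corollary~5.1.2]{AS} says that if all the events had
  probability at most $1/(3(d+1))$, then with positive probability none would
  occur. So one of them has probability greater than $1/(3(d+1))$.

  Let $x$ be a vertex of the corresponding $F_i$. Write
  $F_i'=y+\simp(0,w_1,\ldots,w_q)$ with $y=x+\xi_x$. The vector
  $(y,w_1,\ldots,w_q)$ takes values in $\Ball(x,s)\times\Ball(0,s)^q$ and has
  density at most $Cs^{-n(q+1)}$. Fubini's theorem gives $w_1,\ldots,w_q$ for
  which $D=\simp(0,w_1,\ldots,w_q)$ has the required property, with a constant
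  $c_0$ depending only on $n$.
\end{proof}

\subsection{Passing to larger scales}

\begin{lem}\label{lem:up}
  Let $(x,s)$ be linked and $\Ball(x,20s)\subseteq U$. Assume that $\Sigma$ is
  $\delta$-flat in measure in $\Ball(x,20s)$ with a plane $P$, and that
  $\delta\le\delta_0(n)$. Put $x'=\Pi_P(x)$ and let $D'$ be the closed $q$-disc of
  radius $2s$ centered at $0$ and orthogonal to $P$. Then $|x'-x|\le3s$, and
  $y+\partial D'$ is not free for all $y$ in
  \[
    W'=\{y:|\pi_P(y-x')|<9s,\ |\pi_P^\perp(y-x')|<s/2\}
  \]
  outside a set of measure $C\delta s^n$. In particular $(x',2s)$ is linked.
\end{lem}

\begin{proof}
  Let $s=1$ and $x'=0$, and write $\pi=\pi_P$ and $S=\partial D'$. Let $Z$ be the
  exceptional set. It is $\sigma$-compact and $\HM^m(Z)\le C\delta$. Suppose that
  a compact set $\Gamma$ can be covered by $C\rho^{-q}$ balls of radius $\rho$ for
  each $\rho\le1$. The set of $u$ for which $u+\Gamma$ meets a given ball of radius
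  $\rho$ then has measure at most $C\rho^m$. Covering $Z$ by balls we get
  \begin{equation}\label{eq:translate}
    |\{u:(u+\Gamma)\cap Z\ne\emptyset\}|\le C\delta\,.
  \end{equation}

  Let $D$ be a cell which makes $(x,1)$ linked, and let $Y$ be the set of
  $y\in\Ball(x,1)$ for which $y+\partial D$ is not free. For $y\in Y$ the cell
  $y+D\subseteq\Ball(x,2)$ meets $\Sigma$. By \eqref{eq:translate} one of these
  cells misses $Z$. Hence $|x|\le2+20\delta\le3$.

  The set $\partial D$ is a $1$-Lipschitz image of a $(q-1)$-sphere of radius
  $3$, so it can be covered by $C\rho^{1-q}$ balls of radius $\rho\le1$. Therefore
  the points $y\in\Ball(x,1)$ with $\dist(y+\partial D,P)\le3\eta$ form a set of
  measure at most $C\eta$. Fix $\eta=\eta(n)\le1/3$ so that this is at most
  $c_0/2$. By a covering argument there is $y_0\in Y$ such that
  $\zeta=y_0+\partial D$ satisfies $\dist(\zeta,P)>3\eta$ and the set
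  $Y_0=(Y-y_0)\cap\Ball(0,\eta)$ has measure at least $c(n)$.

  We deform $\zeta$ into $S$ by the homotopy
  \[
    H(v,t)=(1-t)v+2t\,\frac{\pi^\perp v}{|\pi^\perp v|}\,,
    \qquad v\in\zeta,\ t\in[0,1]\,,
  \]
  whose Lipschitz constant is at most $C(n)$. For $w$ in
  $W=\{w:|\pi w|<10,\ |\pi^\perp w|<1\}$ put
  \[
    \Gamma_w=H(\zeta\times[0,1])\cup\{v+tw:v\in S,\ t\in[0,1]\}\,.
  \]
  This set lies in $\Ball(0,11)$, has distance at least $3\eta$ from $P$, and
  satisfies \eqref{eq:translate}. In $\Gamma_w$ the class of $\zeta$ is either zero
  or equal to the class of $w+S$.

  Assume $20\delta<\eta$. If $u\in Y_0$ and $u+\Gamma_w$ misses $Z$, then
  $u+\Gamma_w\subseteq U\setminus\Sigma$. Since $u+\zeta$ is not free, neither is
  $u+w+S$. By \eqref{eq:translate} and Fubini's theorem we can fix $u\in Y_0$ so
  that $u+\Gamma_w$ misses $Z$ for all $w\in W$ outside a set of measure
  $C\delta$. As $W'\subseteq u+W$, the main claim follows. Finally,
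  $\Ball(0,\frac12)\subseteq W'$ and $2^{-n}\omega_n-C\delta\ge2^nc_0$, so $(0,2)$
  is linked.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:link}]
  Lemma~\ref{lem:seed} gives a linked pair $(x_0,2^{-j}r)$ with
  $x_0\in\Ball(a,r)$. Applying Lemma~\ref{lem:up} $j$ times we reach a linked pair
  $(x,r)$. The centers move by less than $3r$ in total, so all the balls used lie
  in $\Ball(a,24r)$. Apply the lemma once more, to $(x,r)$, and let $P$, $Z$ and
  $x'$ be as there. Then $|x'-a|<7r$. For all $y\in W'$ outside a set of measure
  $C\delta r^n$ the disc $y+D'\subseteq\Ball(x',10r)$ meets $\Sigma$. Since also
  $\HM^m(Z)\le C\delta r^m$, we obtain
  \begin{equation}\label{eq:proj}
    \HM^m\Big(\big(P\cap\Ball(x',9r)\big)\setminus
    \Pi_P\big((\Sigma\setminus Z)\cap\Ball(x',10r)\big)\Big)\le C\delta r^m\,.
  \end{equation}
  In particular $\HM^m(\Sigma\cap\Ball(a,17r))\ge cr^m$. Replacing $r$ by $r/17$
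  proves the first claim.

  The first claim applies as well to $\Ball(b,tr)$ for
  $b\in\Sigma\cap\Ball(a,r)$ and $t\le\frac12$. For $t=C\delta^{1/m}$ it shows that
  $\Sigma\cap\Ball(b,tr)\not\subseteq Z$. Hence $\dist(b,P)\le C\delta^{1/m}r$. By
  \eqref{eq:proj}, every point of $P\cap\Ball(x',9r)$ lies within
  $C\delta^{1/m}r$ of $\Sigma$. The plane through $a$ parallel to $P$ now gives the
  bound on $\theta(a,r)$.
\end{proof}

\begin{rem}
  In particular, a closed topological $m$-manifold with $\beta\le\delta$ at all
  points and all small scales has $\theta\le C\delta^{1/m}$ at all points and all
  small scales. This answers \cite[Question~1.6]{DV}.
\end{rem}

\begin{cor}\label{cor:theta}
  Let $p\ge ml$, $\E_p^l(\Sigma)<\infty$ and $\gamma=\gamma_0/m$. If $\Sigma$
  satisfies \eqref{Lk}, then
  \begin{equation}\label{eq:theta}
    \theta(a,r)\le C\big(r^{p-ml}\mu(\Ball(a,25r))\big)^\gamma
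    \qquad\text{for }a\in\Sigma,\ 25r<R\,.
  \end{equation}
  If $\Sigma$ is $m$-fine, the same holds with some $C$ and $R$ depending on
  $\Sigma$.
\end{cor}

\begin{proof}
  Since $\theta\le1$, we may assume that the right-hand side is small. The first
  claim follows from Lemma~\ref{lem:flat} and Proposition~\ref{prop:link}, because
  $s^{p-ml}\mu(\Ball(x,s))$ does not increase on passing to a smaller ball. For the
  second, apply Lemma~\ref{lem:flat} in $\Ball(a,3r)$. As in the last proof, the
  lower bound on the measure in \eqref{eq:fine} gives
  $\beta(a,2r)\le C\delta^{1/m}$. Now use the other inequality in \eqref{eq:fine}.
\end{proof}

\section{Bilipschitz parameterizations}\label{sec:param}

In this section $\Sigma$, $\nu$ and $\eps$ are as in Theorem~\ref{thm:param}, and
$X=\Sigma\cap\CBall(0,3)$. Note that $\theta(z,r)\le\eps$ for $z\in X$ and
$r\le1000$.

As in \cite{Rei,Toro2,DT}, the map $f$ is an infinite composition of maps
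$\sigma_k$ glued from projections onto approximating planes. The $k$-th map
distorts lengths by an amount controlled by the flatness at scale $r_k$. Our
change is to use isometries between planes, in place of projections, near the
points where $\nu$ concentrates. At each scale these points form well separated
clusters, so the isometries do not interfere with each other. Distortion at a
point $z$ then arises only when $\nu(\Ball(z,r))$ drops by a definite factor, and
these contributions are summable.

\subsection{The construction}
Call $z\in X$ \emph{heavy at step $k\ge0$} if
\[
  \nu(\Ball(z,r_k))>\tfrac12\nu(\Ball(z,16r_k))\,,
\]
and \emph{light} otherwise. Two heavy points cannot satisfy
$2r_k\le|z-z'|\le15r_k$. Indeed, $\Ball(z,r_k)$ and $\Ball(z',r_k)$ would be
disjoint and contained in both of the larger balls, so each would have greater
measure than the other. Let $H_k$ be a maximal set of heavy points with mutual
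distances at least $2r_k$. These distances then exceed $15r_k$, and every heavy
point is at distance less than $2r_k$ from $H_k$.

For each $w\in X$ fix a plane $P_k(w)$ optimal for $(w,20r_k)$. To $h\in H_k$, with
$P=P_k(h)$, we attach an affine map
\[
  A_{k,h}(y)=h+G\pi_P(y-h)
\]
with image $P$, where $G$ is an operator on $P-h$ defined as follows. If $k\ge1$
and there is $h'\in H_{k-1}$ with $|h-h'|\le6r_k$, then $h'$ is unique. Put
$P'=P_{k-1}(h')$, let $T:P'-h'\to P-h$ be the restriction of $\pi_P$, and set
$G=(TT^*)^{-1/2}$. By Lemma~\ref{lem:planes}(iii), $\|\pi_P-\pi_{P'}\|\le C\eps$.
Since $TT^*=I-\pi_P\pi_{P'}^\perp\pi_P$ on $P-h$, the operator $G$ is well
defined, and
\begin{equation}\label{eq:G}
  \|G-I\|\le C\|\pi_P-\pi_{P'}\|^2\,,\qquad A_{k,h}|_{P'}\text{ is an isometry.}
\end{equation}
If there is no such $h'$, set $G=I$.

Choose a maximal $r_k$-separated set $N_k\subseteq X$ and a standard smooth
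partition of unity $\{\psi_w\}_{w\in N_k}$ on $V_k=\{y:\dist(y,X)<r_k\}$, with
$\psi_w$ supported in $\Ball(w,3r_k)$. For $h\in H_k$ choose a standard cutoff
$\chi_h$, equal to $1$ on $\Ball(h,4r_k)$ and supported in $\Ball(h,5r_k)$. On
$V_k$ define
\[
  \sigma_k=\Big(1-\sum_{h\in H_k}\chi_h\Big)\sum_{w\in N_k}\psi_w\Pi_{P_k(w)}
  +\sum_{h\in H_k}\chi_hA_{k,h}\,.
\]
Then $\sigma_k=A_{k,h}$ on $V_k\cap\Ball(h,4r_k)$. We abbreviate the definition to
\[
  \sigma_k=\sum_j\varphi_jA_j\,,\qquad
  A_j(y)=x_j+G_j\pi_{P_j}(y-x_j)\,,\qquad P_j=P_k(x_j)\,.
\]
Here $\sum\varphi_j=1$, the supports of the $\varphi_j$ lie in $\Ball(x_j,5r_k)$
and have bounded overlap, and $\|D^i\varphi_j\|\le Cr_k^{-i}$ for $i=0,1,2$.

\begin{lem}\label{lem:sigma}
  Let $z\in X$, $k\ge0$, $t=\theta(z,200r_k)$, and let $Q$ be optimal for
  $(z,200r_k)$. Let $i\in\{k-1,k\}$, $i\ge0$, and $y\in\Ball(z,r_i)$. Every term of
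  $\sigma_i$ whose support contains $y$ satisfies
  \begin{equation}\label{eq:terms}
    \|\pi_{P_j}-\pi_Q\|\le Ct\,,\qquad|\Pi_{P_j}(y)-\Pi_Q(y)|\le Ctr_k\,,
    \qquad\|G_j-I\|\le Ct^2\,.
  \end{equation}
  Consequently
  \begin{equation}\label{eq:sigma}
    |\sigma_i(y)-\Pi_Q(y)|+r_k\|D\sigma_i(y)-\pi_Q\|+r_k^2\|D^2\sigma_i(y)\|
    \le Ctr_k\,.
  \end{equation}
\end{lem}

\begin{proof}
  Each plane entering such a term, including the plane $P'$ used to define $G_j$,
  is optimal for some $(w,s)$ with $|w-z|\le24r_k$ and $20r_k\le s\le80r_k$. So
  \eqref{eq:terms} follows from Lemma~\ref{lem:planes}(iii) and \eqref{eq:G}. For
  \eqref{eq:sigma} differentiate $\sigma_i-\Pi_Q=\sum\varphi_j(A_j-\Pi_Q)$.
\end{proof}

From now on $P$ denotes a plane optimal for $(0,1000)$. On
$\Omega=P\cap\Ball(0,2)$ put $f_0=\id$ and $f_{k+1}=\sigma_k\circ f_k$. Fix
$x\in\Omega$ and write $z_k=f_k(x)$. We claim that
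\begin{equation}\label{eq:traj}
  \dist(z_k,X)\le C_1\eps r_k\,,\qquad|z_{k+1}-z_k|\le C\eps r_k\,.
\end{equation}
The first bound holds for $k=0$ if $C_1\ge1000$. Assume it for $k$, and apply
Lemma~\ref{lem:sigma} at a point $w\in X$ nearest to $z_k$. Then
$|z_{k+1}-\Pi_Q(z_k)|\le C\eps r_k$, with $C$ independent of $C_1$. Also
$|\Pi_Q(z_k)-z_k|\le|z_k-w|$ and $\dist(\Pi_Q(z_k),\Sigma)\le200\eps r_k$. This
gives the second bound, so $|z_{k+1}|\le2+C\eps$. If $C_1$ is large, it then gives
the first bound for $k+1$.

Thus the $f_k$ are well defined and smooth, and they converge to a continuous map
$f:\Omega\to X$ with
\begin{equation}\label{eq:conv}
  |f-f_k|\le C\eps r_k\,.
\end{equation}

\subsection{Estimates on the distortion}
Keep $x$ fixed and put $z=f(x)$. Let $Q_k$ be optimal for $(z,200r_k)$, and set
\[
  \pi_k=\pi_{Q_k}\,,\quad L_k=Df_k(x)\,,\quad B_k=D^2f_k(x)\,,\quad
  t_0=\eps\,,\quad t_k=\theta(z,200r_k)\ \ (k\ge1)\,.
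\]
By Lemma~\ref{lem:planes}(iii), $t_{k+1}+\|\pi_{k+1}-\pi_k\|\le Ct_k$. We claim
that for all $v\in P$
\begin{equation}\label{eq:L}
  \dist(z_k,Q_k)\le Ct_kr_k\,,\qquad|\pi_k^\perp L_kv|\le Ct_k|L_kv|\,,\qquad
  |L_{k+1}v-L_kv|\le Ct_k|L_kv|\,.
\end{equation}
The third bound follows from the second and \eqref{eq:sigma} with $i=k$. For $k=0$
the first two follow from Lemma~\ref{lem:planes}(iii). For $k\ge1$,
\eqref{eq:sigma} with $i=k-1$ gives the first bound, and also
$|\pi_k^\perp L_kv|\le Ct_k|L_{k-1}v|$. From the previous step we need only
$|L_{k-1}v|\le2|L_kv|$, so the constants do not grow with $k$.

The chain rule gives
\begin{equation}\label{eq:chain}
  B_{k+1}=D^2\sigma_k(z_k)(L_k\,\cdot\,,L_k\,\cdot\,)+D\sigma_k(z_k)B_k\,,
  \qquad B_0=0\,.
\end{equation}

\begin{lem}\label{lem:dist}
  For all $k\ge0$ and $v\in P$,
  \[
    \big||L_kv|-|v|\big|\le C\eps|v|\,,\qquad
    r_k\|B_k\|\le C\sum_{j<k}2^{-3(k-j)/4}\,t_j\le C\eps\,.
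  \]
\end{lem}

\begin{proof}
  Suppose that $z$ is heavy at steps $k-1$ and $k$. Take $h'\in H_{k-1}$ and
  $h\in H_k$ with $|z-h'|<2r_{k-1}$ and $|z-h|<2r_k$. Then $|h-h'|<6r_k$. By
  \eqref{eq:conv}, $\sigma_{k-1}=A_{k-1,h'}$ near $z_{k-1}$ and $\sigma_k=A_{k,h}$
  near $z_k$. So $L_kv$ is parallel to $P_{k-1}(h')$, and \eqref{eq:G} gives
  $|L_{k+1}v|=|L_kv|$.

  At any other step the length changes by a factor $1+O(t_k)$, by \eqref{eq:L}.
  Since $t_{k+1}\le Ct_k$, the first claim will follow from
  \begin{equation}\label{eq:light}
    \sum_{k\in\mathcal L}t_k\le C\eps\,,\qquad
    \mathcal L=\{k\ge1:z\text{ is light at step }k\}\,.
  \end{equation}
  The numbers $a_k=\nu(\Ball(z,r_k))^\gamma$, $k\in\Z$, are nonincreasing and lie
  in $[0,1]$. For $k\in\mathcal L$ and $i\ge4$ we have $a_k\le2^{-\gamma}a_{k-i}$,
  hence $a_{k-i}\le C(a_{k-i}-a_k)$. By \eqref{eq:hyp},
  \[
    \sum_{k\in\mathcal L}t_k
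    \le C\eps\sum_{i\ge8}2^{-i\gamma}\sum_{k\in\mathcal L}a_{k-i}
    \le C\eps\sum_{i\ge8}2^{-i\gamma}\sum_{k\ge1}(a_{k-i}-a_k)
    \le C\eps\sum_{i\ge8}i\,2^{-i\gamma}\,.
  \]
  This is \eqref{eq:light}. Now \eqref{eq:chain} and \eqref{eq:sigma} give
  $r_{k+1}\|B_{k+1}\|\le Ct_k+\frac12(1+C\eps)r_k\|B_k\|$. The second claim follows
  because $\frac12(1+C\eps)\le2^{-3/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:param}]
  Taylor's formula for $f_k$ on the convex set $\Omega$, together with
  Lemma~\ref{lem:dist} and \eqref{eq:conv}, gives
  \begin{equation}\label{eq:affine}
    |f(y)-f(x)-Df_k(x)(y-x)|\le C\eps r_k\qquad\text{if }|y-x|\le4r_k\,.
  \end{equation}
  Choosing $k$ with $2r_k\le|y-x|<4r_k$ we see that $f$ is
  $(1+C\eps)$-bilipschitz. The bound on $|f(x)-x|$ is \eqref{eq:conv} for $k=0$.

  Let $w\in\Sigma\cap\Ball(0,1)$ and $d=\dist(w,f(\Omega))$. Then $d\le C\eps$, and
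  the distance is attained at some $z=f(x)$ with $|x|\le1+C\eps$. Suppose that
  $d>0$, and choose $k$ with $r_k/2<d\le r_k$. We have
  $\dist(w,Q_k)\le200\eps r_k$. By \eqref{eq:L}, the $m$-dimensional range of $L_k$
  makes an angle at most $C\eps$ with $Q_k$. So there is $v\in P$ with
  $|v|\le2r_k$ and $|w-z-L_kv|\le C\eps r_k$. Then $x+v\in\Omega$, and
  \eqref{eq:affine} gives $|f(x+v)-w|\le C\eps r_k<d$. This contradiction shows
  that $w\in f(\Omega)$.
\end{proof}

\subsection{Sobolev estimates}

\begin{prop}\label{prop:sob}
  The map $f$ constructed above has the following properties.
  \begin{enumerate}[label=\textup{(\alph*)}]
  \item If $l\ge2$ and $p=ml$, then
    $[f]_l^p\le C\eps^p+C\sum_{k\ge1}r_k^{-m}\int_X\theta(z,200r_k)^p\,d\HM^m_z$.
  \item If $g$ is a Borel function with $\theta(z,r)\le rg(z)$ for $z\in X$ and
    $r\le200$, then $[f]_1\le C\eps+C\|g\|_{L^m(X,\HM^m)}$.
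  \end{enumerate}
\end{prop}

\begin{proof}
  (a) Regard $t_k$ as a function of $x$. Put $v_k=Df_{k+1}-Df_k$ and
  $b_k=\|v_k\|_{L^p}+r_k\|Dv_k\|_{L^p}$. By \eqref{eq:L} and Lemma~\ref{lem:dist},
  \[
    b_k\le C\sum_{j\le k}2^{-3(k-j)/4}\|t_j\|_{L^p(\Omega)}\,.
  \]
  Since $Df_0$ is constant and $\Omega$ is convex,
  \[
    \|Df(\cdot+h)-Df\|_{L^p(\Omega\cap(\Omega-h))}
    \le C\sum_k\min\{1,|h|/r_k\}\,b_k\,.
  \]
  Integrate the $p$-th power against $|h|^{-2m}dh$ over dyadic shells. As
  $0<m/p\le\frac12<\frac34$, two applications of Young's inequality for series
  give
  \[
    [f]_l^p\le C\sum_kr_k^{-m}b_k^p\le C\sum_kr_k^{-m}\|t_k\|_{L^p(\Omega)}^p\,.
  \]
  It remains to change variables by the bilipschitz map $f$.

  (b) We first show that the tangential part of $D^2\sigma_k$ is quadratically
  small:
  \begin{equation}\label{eq:quad}
    \|\pi_kD^2\sigma_k(z_k)(L_k\,\cdot\,,L_k\,\cdot\,)\|\le Ct_k^2/r_k\,.
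  \end{equation}
  We have $\sigma_k-\id=\sum\varphi_j(A_j-\id)$ and
  \[
    A_j(y)-y=-\pi_{P_j}^\perp(y-x_j)+(G_j-I)\pi_{P_j}(y-x_j)\,.
  \]
  By \eqref{eq:terms} and \eqref{eq:L}, the relevant terms satisfy
  $\|\pi_k\pi_{P_j}^\perp\|\le Ct_k$, $|\pi_{P_j}^\perp(z_k-x_j)|\le Ct_kr_k$ and
  $\|\pi_{P_j}^\perp L_k\|\le Ct_k$. Hence $|\pi_k(A_j(z_k)-z_k)|\le Ct_k^2r_k$ and
  $\|\pi_k(DA_j-I)L_k\|\le Ct_k^2$. The Leibniz rule now gives \eqref{eq:quad}.

  From \eqref{eq:chain}, \eqref{eq:sigma}, \eqref{eq:quad} and
  $\|\pi_{k+1}-\pi_k\|\le Ct_k$ we obtain
  \begin{align}
    \|B_{k+1}\|&\le\|\pi_kB_k\|+Ct_k\|B_k\|+Ct_k/r_k\,,\label{eq:B1}\\
    \|\pi_{k+1}B_{k+1}\|&\le\|\pi_kB_k\|+Ct_k\|B_k\|+Ct_k^2/r_k\,.\label{eq:B2}
  \end{align}
  Assume that $M=\eps+g(z)$ is finite. Then $t_k\le200Mr_k$ for all $k$. Let $k_0$
  be the first $k\ge0$ with $Mr_k\le\eps$. For $k\le k_0$, Lemma~\ref{lem:dist} and
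  $B_0=0$ give $\|B_k\|\le CM$. Moreover $\sum_{k\ge k_0}t_k\le400\eps$. Put
  $S_k=\max_{j\le k}\|B_j\|$. Summing \eqref{eq:B2} from $k_0$ and inserting the
  result in \eqref{eq:B1} yields $S_{k+1}\le CM+C\eps S_k$ for $k\ge k_0$. Hence
  \[
    \|D^2f_k(x)\|\le C\big(\eps+g(f(x))\big)\qquad\text{for all }k\,.
  \]
  If $g\in L^m(X,\HM^m)$, the $D^2f_k$ are thus dominated by one function in
  $L^m(\Omega)$, and the claim follows on passing to a weak limit.
\end{proof}

\subsection{Graphs of Sobolev functions}

\begin{proof}[Proof of Corollary~\ref{cor:toro}]
  Let $e>0$ be small. After a translation and a dilation of the graph, the given
  point is $0$ and $\int|D^2u|^m\le e^m$, the integral being taken over
  $\{|x|\le10^4\}$. Let $\Sigma$ be the graph over this ball, and let $\nu$ be the
  image of $e^{-m}|D^2u|^m\,dx$ on $\Sigma$. Take $z=(x,u(x))\in\CBall(0,3)$ and
  $r\le1000$. Let $B\subseteq\R^m$ be the ball of radius $2r$ about $x$, and put
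  $h=\|D^2u\|_{L^m(B)}\le e$.

  By the Sobolev--Poincar\'e inequality there is an affine function $A$ with
  $A(x)=u(x)$ and $|u-A|\le Chr$ on $B$. Let $Q$ be its graph and
  $\Lambda=(1+|DA|^2)^{1/2}$. The part of $\Sigma$ over $B$ lies within
  $Chr/\Lambda$ of $Q$. By the intermediate value theorem, the segment normal to
  $Q$ of half-length $2Chr/\Lambda$ centered at any point of $Q\cap\Ball(z,r)$
  meets $\Sigma$. So $\theta(z,r)\le Ch/\Lambda$. The part of $\Sigma$ over $B$
  also lies in $\Ball(z,s)$ with $s=3\Lambda r$. Therefore
  \[
    \theta(z,r)\le Ce\,\frac rs\,\nu(\Ball(z,s))^{1/m}\,,
  \]
  and Theorem~\ref{thm:param} applies with $\gamma=1/m$ and $\eps=Ce$.
\end{proof}

\section{Optimal Sobolev regularity}\label{sec:optimal}

\subsection{The proof of Theorem~\ref{thm:uniform}}
Let $\Sigma$ be as in Theorem~\ref{thm:main} and $p=ml$. We apply
Theorem~\ref{thm:param} twice. The first application uses the exponent $\gamma$ of
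Corollary~\ref{cor:theta}. It gives enough regularity to improve that exponent to
$1/p$.

Suppose that $0\in\Sigma$, $\mu(\Ball(0,10^5))\le e$ and $R>10^5$. By
\eqref{eq:theta}, condition \eqref{eq:hyp} holds with $\eps=Ce^\gamma$ and with
$\nu$ the restriction of $\mu/e$ to $\Ball(0,10^5)$. By \eqref{eq:noatoms} and
scaling we can arrange this at any point of $\Sigma$ with $e$ as small as we wish.
So $\Sigma$ is a closed topological manifold, and it satisfies \eqref{Lk} with
$R=\infty$. Hence \eqref{eq:theta} holds for all $r$, with a constant independent
of $\Sigma$.

It follows that there is $e_1=e_1(m,n,l)>0$ such that, if $z\in\Sigma$ and
$\mu(\Ball(z,10^5r))\le e_1$, then
\begin{equation}\label{eq:first}
  \theta(z,r)\le\theta_*\,,\qquad
  cr^m\le\HM^m(\Sigma\cap\Ball(z,r))\le Cr^m\,,\qquad
  \theta(z,r)\le C\beta(z,4r)\,.
\end{equation}
The first two claims are immediate from \eqref{eq:theta} and
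Theorem~\ref{thm:param}. The third follows by the usual degree argument (cf.\
\cite[\S3]{DV}). Let $z=0$ and $r=1$, and let $P$ and $f$ be as in
Theorem~\ref{thm:param}. Let $Q$ attain $\beta=\beta(0,4)$, which we may assume to
be small. Then $\|\pi_P-\pi_Q\|\le C(\eps+\beta)$. So on $Q\cap\CBall(0,\frac32)$
the map $\pi_Q\circ f\circ\pi_P$ is within $C(\eps+\beta)$ of the identity. By
Brouwer's theorem its image contains $Q\cap\Ball(0,1)$. Thus every point of
$Q\cap\Ball(0,1)$ is within $4\beta$ of $\Sigma$.

Now normalize the ball in Theorem~\ref{thm:uniform} to be $\Ball(0,10^{12})$, and
let $e_0\le e_1$. Then \eqref{eq:first} holds for $z\in\Sigma\cap\Ball(0,10^6)$ and
$r\le10^6$, which covers all the balls used below. For $l\ge2$ and $j\in\Z$ define
$\mu_j$ like $\mu$, but integrating only over tuples with
$r_j/8\le|x_0-x_1|\le2r_j$. Then $\sum_j\mu_j\le5\mu$.

\begin{lem}\label{lem:sharp}
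  Let $z\in\Sigma\cap\Ball(0,10^4)$ and $r\le10^4$. If $l=1$, then
  $\theta(z,r)\le Cr\K_1(z)$. If $l\ge2$ and $8r\le r_k<16r$, then
  \[
    \theta(z,r)^p\le C\sum_{j\ge k}2^{k-j}\mu_j(\Ball(z,r_k))\,.
  \]
\end{lem}

\begin{proof}
  If $x_0,\ldots,x_m$ is a $c_*$-frame in a ball of radius $s$ and $u$ lies in that
  ball, then
  \begin{equation}\label{eq:height}
    \dist(u,\aff\{x_0,\ldots,x_m\})\le Cs^2\K(x_0,\ldots,x_m,u)\,.
  \end{equation}
  For $l=1$ use the frame $w_0=z,w_1,\ldots,w_m$ of Lemma~\ref{lem:planes}(ii) in
  $\Ball(z,4r)$. This gives $\beta(z,4r)\le Cr\K_1(z)$, and we conclude by
  \eqref{eq:first}.

  Let $l\ge2$ and let $B$ be a ball of radius $r_j$ centered on $\Sigma$. In
  \eqref{eq:height} bound $\K$ by $\K_l$ of the first $l$ variables and take
  $p$-th powers. Average over $u\in\Sigma\cap B$ and over
  $x_i\in\Sigma\cap\Ball(w_i,c_*r_j)$, with $w_i$ from
  Lemma~\ref{lem:planes}(ii). By \eqref{eq:first} and $p=ml$, we find a plane $P_B$
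  such that
  \begin{equation}\label{eq:Lp}
    r_j^{-m}\int_{\Sigma\cap B}\dist(u,P_B)^p\,d\HM^m_u\le Cr_j^p\mu_j(B)\,.
  \end{equation}

  Fix $y\in\Sigma\cap\Ball(z,r_{k+1})$. Put $U_k=\Ball(z,r_k)$ and
  $U_j=\Ball(y,r_j)$ for $j>k$. These balls are nested. Write $P_j=P_{U_j}$ and
  $a_j=\mu_j(U_j)^{1/p}$. By \eqref{eq:Lp}, Chebyshev's inequality and
  Lemma~\ref{lem:planes}(ii), some $c_*$-frame in $U_{j+1}$ lies within
  $C(a_j+a_{j+1})r_j$ of both $P_j$ and $P_{j+1}$. Lemma~\ref{lem:planes}(i) gives
  \[
    |\dist(y,P_j)-\dist(y,P_{j+1})|\le C(a_j+a_{j+1})r_j\,.
  \]
  Also $\dist(y,P_j)\le Cr_j\to0$. Summing and using H\"older's inequality, we get
  \[
    \Big(\frac{\dist(y,P_k)}{r_k}\Big)^p
    \le C\Big(\sum_{j\ge k}2^{k-j}a_j\Big)^p
    \le C\sum_{j\ge k}2^{k-j}\mu_j(\Ball(z,r_k))\,.
  \]
  The plane $P_k$ does not depend on $y$. Translating it to pass through $z$, we
  obtain the same bound for $\beta(z,4r)^p$, and we conclude by \eqref{eq:first}.
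\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
  Let $z\in X=\Sigma\cap\CBall(0,3)$ and $r\le1000$. We claim that
  \[
    \theta(z,r)\le C\mu(\Ball(z,16r))^{1/p}\,.
  \]
  For $l\ge2$ this follows at once from Lemma~\ref{lem:sharp}. For $l=1$ we have
  $\theta(z,r)\le C\theta(w,4r)\le Cr\K_1(w)$ for all $w\in\Sigma\cap\Ball(z,r)$,
  and we average the $m$-th power over $w$. So Theorem~\ref{thm:param} applies with
  $\gamma=1/p$ and $\eps=Ce^{1/p}$, and it gives the map $f$.

  It remains to bound $[f]_l$. For $l=1$ use Proposition~\ref{prop:sob}(b) with
  $g=C\K_1$. For $l\ge2$, Fubini's theorem and \eqref{eq:first} give
  $\int_X\mu_j(\Ball(z,r_k))\,d\HM^m_z\le Cr_k^m\mu_j(\Ball(0,10^5))$ for
  $k\ge-10$. Hence, by Lemma~\ref{lem:sharp} with $k=i-11$,
  \[
    \sum_{i\ge1}r_i^{-m}\int_X\theta(z,200r_i)^p\,d\HM^m_z
    \le C\sum_k\sum_{j\ge k}2^{k-j}\mu_j(\Ball(0,10^5))\le Ce\,,
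  \]
  and Proposition~\ref{prop:sob}(a) applies.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Part (a) follows from Theorem~\ref{thm:uniform} and \eqref{eq:noatoms}. If
  $p>ml$, Corollary~\ref{cor:theta} gives $\theta(x,r)\le C_\Sigma r^\tau$ for all
  $x\in\Sigma$ and $r\le1$, with some $\tau\in(0,1)$. By David, Kenig and Toro
  \cite[Proposition~9.1]{DKT}, a closed set with this property is a $C^{1,\tau}$
  submanifold. Closed $C^1$ submanifolds are $m$-fine in the sense of
  \cite[\S2.2]{Kol}, so \cite[Theorem~3]{Kol} gives (b).

  For the converse we argue as is done for graphs in \cite{BK,KSvdM1}. Condition
  \eqref{Lk} was checked in Section~\ref{sec:lk}. Cover $\Sigma$ by finitely many
  $L$-bilipschitz charts $f:\Omega\to\Sigma$. Constants may now depend on
  $\Sigma$, and we have $\HM^m(\Sigma\cap\Ball(z,r))\le Cr^m$. There is $\rho>0$
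  such that each $z\in\Sigma$ equals $f(x)$ in a chart where, for $r\le\rho$, the
  $m$-ball $B$ of radius $Lr$ about $x$ lies in $\Omega$ and
  $\Sigma\cap\Ball(z,r)\subseteq f(B)$. Thus
  \[
    r\beta(z,r)\le2\inf_{A\text{ affine}}\ \sup_B|f-A|\,.
  \]

  Let $l\ge2$, so that $p=ml>m$. Morrey's inequality gives
  \[
    \beta(z,r)^p\le Cr^{-2m}\int_B\int_B\|Df(u)-Df(v)\|^p\,du\,dv\,.
  \]
  By \eqref{eq:Kbeta}, $\K_l(x_0,\ldots,x_{l-1})^p$ is at most
  $C+C\sum_k(\beta(x_0,r_k)/r_k)^p$, the sum being over those $k$ with
  $\max_i|x_i-x_0|<r_k\le\rho$. Integrating and using Fubini's theorem, we find
  \[
    \E_p^l(\Sigma)\le C+C\sum_{r_k\le\rho}r_k^{-m}\int_\Sigma\beta(z,r_k)^p\,d\HM^m_z
    \le C+C\sum_f[f]_l^p<\infty\,.
  \]

  Let $l=1$ and $m\ge2$, and fix $t\in(m/2,m)$. The Sobolev--Poincar\'e inequality
  gives $\beta(z,r)\le Cr(r^{-m}\int_B\|D^2f\|^t)^{1/t}$. By \eqref{eq:Kbeta},
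  $\K_1(z)\le C+C\big(\mathcal M(\|D^2f\|^t)(x)\big)^{1/t}$, where $\mathcal M$ is
  the Hardy--Littlewood maximal operator. Since $\mathcal M$ is bounded on
  $L^{m/t}$, the energy is finite.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:any}]
  Fix a small $\delta>0$. By Lemma~\ref{lem:flat} and \eqref{eq:noatoms}, $\Sigma$
  is $\delta$-flat in measure in all sufficiently small balls. Up to an
  $\HM^{m+1}$-null set, the part of $\Sigma$ in such a ball of radius $r$ is
  covered by $C\delta^{-m}$ balls of radius $2\delta r$. This step multiplies the
  sum of the $(m+1)$-th powers of the radii by at most $C\delta\le\frac12$.
  Iterating, we get $\HM^{m+1}(\Sigma)=0$. Hence almost every translate of a
  $(q-1)$-dimensional polyhedron misses $\Sigma$.

  Call a ball $B$ \emph{trivial} if
  $\Hq(B\setminus\Sigma)\to\Hq(\R^n\setminus\Sigma)$ is zero. Let $\Sigma_0$ be the
  complement of the union of all trivial balls. It is a compact subset of
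  $\Sigma$. The map in the statement is onto, since a polyhedral cycle can be
  translated off $\Sigma$. Suppose that a polyhedral cycle in
  $\R^n\setminus\Sigma$ bounds a polyhedral chain in $\R^n\setminus\Sigma_0$.
  Subdivide the chain until each simplex lies in a trivial ball, and translate it
  slightly so that its $(q-1)$-skeleton misses $\Sigma$. The boundary of each
  simplex then bounds in $\R^n\setminus\Sigma$. So the map is also injective.

  No ball centered on $\Sigma_0$ is trivial. By injectivity, $\Sigma_0$ therefore
  satisfies \eqref{Lk} with $R=\infty$. As $\E_p^l(\Sigma_0)\le\E_p^l(\Sigma)$,
  Theorem~\ref{thm:main} applies to $\Sigma_0$.
\end{proof}

\subsection{Examples}\label{sec:examples}
For $T=(x_0,\ldots,x_{m+1})$ write $\rho=\max_i|x_i|$.

\begin{ex}
  The range $p\ge ml$ cannot be enlarged. Let $\Sigma\subseteq\R^{m+1}\subseteq\R^n$
  be a union of two topological $m$-spheres which meet only at $0$, are smooth
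  elsewhere, and near $0$ form the cone $y_{m+1}^2=y_1^2+\cdots+y_m^2$. Small
  normal spheres at smooth points are linked with $\Sigma$, so \eqref{Lk} holds.
  But $\Sigma$ is not a manifold. We have $\K(T)\le C/\rho$. This is clear if
  $\diam T\ge c\rho$, and otherwise it follows from \eqref{eq:Kbeta}, because $T$
  lies in a smooth patch of curvature at most $C/\rho$. Hence
  $\K_l\le C/\max_{i<l}|x_i|$, and $\E_p^l(\Sigma)<\infty$ for every $p<ml$.
\end{ex}

\begin{ex}
  If $ml>1$, the charts in Theorem~\ref{thm:main}(a) cannot be replaced by
  Lipschitz graphs. Let $O_\phi$ be the rotation by the angle $\phi$ in the
  $(y_1,y_{m+1})$-plane. Put $\Phi(y)=O_{\phi(|y|)}y$, where $\phi$ is smooth on
  $(0,\infty)$, equals $\log\log(1/t)$ for small $t$ and vanishes for large $t$.
  The map $\Phi$ is bilipschitz. Let $\Sigma$ be the image under $\Phi$ of a smooth
  closed manifold which agrees with $\R^m$ near $0$.

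  For small $\rho$ we have $|\Phi-O_{\phi(\rho)}|\le C\rho/\log(1/\rho)$ on
  $\CBall(0,\rho)$, and $\|D^2\Phi(y)\|\le C/(\rho\log(1/\rho))$ for $|y|=\rho$.
  Distinguishing the same two cases as above, we get
  $\K(T)\le C/(\rho\log(1/\rho))$ for small $\rho$, while $\K$ is bounded
  otherwise. So
  \[
    \E_{ml}^l(\Sigma)\le C+C\int_0^{1/2}\frac{d\rho}{\rho\,(\log(1/\rho))^{ml}}<\infty\,.
  \]
  Every plane $O_\phi\R^m$ is a limit of dilations of $\Sigma$ at $0$. For any
  plane $Q$, the determinant of $\pi_QO_\phi|_{\R^m}$ changes sign when $\phi$
  increases by $\pi$. Hence one of these limits contains a nonzero vector
  orthogonal to $Q$. Thus $\Sigma$ has no tangent plane at $0$, and near $0$ it is
  not a Lipschitz graph over any plane.
\end{ex}

\end{document}
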